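# Global solutions of non-integrable KdV and Schrödinger equations for arbitrary bounded smooth data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove global well-posedness on the line, for bounded data with no decay, periodicity, smallness or spectral assumption, for two families of non-integrable equations. The first is a class of generalized KdV equations that includes the nonlinearities $\sin u$ and $g(u)-u^3$ with $g''$ bounded. The second is the defocusing Schrödinger equation with any polynomial nonlinearity. Three bounded derivatives of the data suffice. Solutions grow at most exponentially, and spatial almost periodicity is preserved. For KdV itself we obtain bounded global solutions for all data in $C^s$, $s>3/2$.

## 1. Introduction

We study, for $x\in\mathbb R$,
$$u_t+u_{xxx}+\partial_xf(u)=0,\qquad u\text{ real},\tag{gKdV}$$
$$iu_t+u_{xx}=p(|u|^2)u.\tag{NLS}$$
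The data are bounded but have no prescribed behaviour at infinity; an example is $A\cos x+B\cos\sqrt2x$. Mass and energy are then infinite. Since high frequencies travel arbitrarily fast, an unlimited amount of energy could reach one place in finite time.

### Previous results

*Perturbations of a background.* Palacios [17] proved local well-posedness of (gKdV) in $\Psi+H^s$, $s>1/2$, for entire $f$, and global well-posedness for $s\ge1$ when $|f''|\lesssim1$. The bounded background $\Psi(t,x)$ must be known in advance to solve the equation up to an $H^{s+}$ error. Laurens [15] treated $H^{-1}$ perturbations of suitable KdV solutions. Klaus and Kunstmann [9] proved global well-posedness of defocusing polynomial NLS in $H^1(\mathbb R)+H^{5/2+}(\mathbb T)$.

*General bounded data, locally in time.* Zhao [21] proved local well-posedness for polynomial nonlinearities. Chapouto, Killip and Vişan [2] proved that bounded solutions of KdV are unique, and pointed out the lack of robust methods for a priori bounds. Dodson, Soffer and Spencer [5] stated global existence for NLS with bounded smooth data as an open problem.

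*Integrable equations, globally in time.* Building on Kotani [12], Zhang [20] obtained global classical KdV solutions for all data in $W^{5,\infty}$; see also [11]. Li and Lukić [14] treated a class of almost periodic data for defocusing mKdV. Cubic NLS was solved by Kotani, Wang, Xu and Zhang [13] in $M^{\infty,1}_5$, and in the defocusing case by Klaus [8] in $M^{\infty,1}$.

The results in the last group rest on Lax pairs. To my knowledge, no global result for general bounded smooth data was known for any non-integrable case of (gKdV) or (NLS).

### New results

Let $P_K$, $K=1,2,4,\dots$, be the Littlewood–Paley projections, and put $\|F\|_{L^2[R]}=\sup_{|I|=R}\|F\|_{L^2(I)}$. We use the Besov version of Zhao's spaces:
$$\|u\|_{X^\sigma_d}=\sup_K K^\sigma\|P_Ku\|_{L^2[K^d]},\qquad d=2\text{ for (gKdV)},\quad d=1\text{ for (NLS)}.$$
If $C^s$ denotes the Hölder–Zygmund space of bounded functions, then
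$$H^\sigma(\mathbb R)+C^{\sigma+d/2}\subset X_d^\sigma\subset C^{\sigma-1/2}.$$
We call the equation *globally well-posed in $X_d^\sigma$* if the following hold.

- **(a)** Each $u_0\in X_d^\sigma$ has a distributional solution $u\in C(\mathbb R;L^\infty)\cap L^\infty_{\rm loc}(\mathbb R;X_d^\sigma)$, with bounds uniform on bounded sets of data.
- **(b)** The solution is unique in $L^\infty_{\rm loc}(\mathbb R;W^{1,\infty})$.
- **(c)** On bounded subsets of $X_d^\sigma$, the map $u_0\mapsto u$ is uniformly continuous from $L^\infty$ to $C([-t_0,t_0];X_d^{\sigma'})$, for all $t_0>0$ and $\sigma'<\sigma$.
- **(d)** If $u_0$ is almost periodic, so is $u(t)$ for every $t$.

**Theorem 1.** *Let $f(u)=g(u)-\beta u^3$, where $\beta\ge0$ and $g'$ is Lipschitz. If $\beta=0$, assume also $\int_0^ug\le C(1+u^2)$. For $3/2<\sigma<2$, (gKdV) is globally well-posed in $X_2^\sigma$, and*
$$\|u(t)\|_{X_d^\sigma}\le Ce^{C|t|},\qquad C=C(\|u_0\|_{X^\sigma_d}).\tag{1.1}$$
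*If $f$ is smooth, (a)–(d) hold for every $\sigma>3/2$.*

Examples are $\sin u$, $\cos u$, $-|u|u$, $\pm u^3/(1+u^2)$, and the defocusing mKdV and Gardner nonlinearities plus any perturbation with bounded second derivative.

**Theorem 2.** *Let $p$ be a real polynomial of degree $n\ge1$ with positive leading coefficient. For every $\sigma>3/2$, (NLS) is globally well-posed in $X_1^\sigma$, and (1.1) holds.*

This covers $iu_t+u_{xx}=|u|^{2n}u$ for every $n$. Both theorems apply to all data in $C^3_b$. For smooth nonlinearities they give global flows on $C_b^\infty$.

**Corollary 3.** *KdV is globally well-posed in $X_2^\sigma\supset H^\sigma+C^{\sigma+1}$ for every $\sigma>1/2$, with (b) replaced by uniqueness among bounded solutions. For $\sigma<1$, (1.1) holds.*

These are the regularity exponents of the local theorem in [17]. The result is now global, and the background need not satisfy any equation. The corollary also lowers the five derivatives of [20] to any $s>3/2$. Below $3/2$, even the Airy flow does not map $C^s$ to $L^\infty$.

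For cubic NLS, [8] needs less regularity than Theorem 2. We do not treat focusing NLS, focusing mKdV, non-integrable $f$ of focusing quadratic growth, or (gKdV) with powers higher than three.

### Method

Suppose the solution has little energy above frequency $N$, and energy density $O(E)$ on intervals of length $N^d$. We show that this persists, with $8N$ in place of $N$, for a time that depends on $E$ but **not on $N$**. The large-scale energy density $E$ does not increase, so the step can be repeated indefinitely.

The solution may be as large as a power of $N$. However, a high-frequency wave crosses the large part quickly. We quantify this with an interaction functional between high-frequency mass and low-frequency *nonlinear energy*. For (gKdV) two more ideas are needed: the unknown $u_{xx}+f(u)$, and a local Rayleigh quotient that exposes a null structure for non-polynomial $f$.

Interaction functionals go back to [3]. We use them in the bilinear, frequency-localized manner of Planchon–Vega [18] and Ifrim–Tataru [6]. The pairing of mass with energy for gKdV is suggested by Tao [19]. Frequency-dependent time intervals come from Koch–Tzvetkov [10], and the recursion in frequency resembles Dodson's long-time Strichartz estimates [4].

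## 2. Notation and tools

The letters $K,M,N$ denote dyadic numbers, $D=-i\partial_x$, and $F^h(x)=F(x+h)$. Let $P_{\le K}=\varphi(D/K)$, where $\varphi$ is real, smooth, even, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put $P_1=P_{\le1}$, $P_K=P_{\le K}-P_{\le K/2}$ and $\tilde P_K=P_{K/2}+P_K+P_{2K}$. The parts of $P_K$ on $\pm\xi>0$ are $P_K^\pm$.

Bernstein's inequality reads $\|F\|_\infty\lesssim K^{1/2}\|F\|_{L^2[1]}$ when $F$ has spectrum in $|\xi|\lesssim K$. For a time interval $J$, set
$$\|F\|_{q,r;R}=\sup_{|I|=R}\|F\|_{L^q(J;L^r(I))},\qquad \|F\|_{q;R}=\|F\|_{q,q;R}.$$
A *cutoff for $I$* is a rescaled translate of a fixed bump function with $1_I\le\chi\le1_{3I}$.

**Domination.** We write $X\preceq F_1\cdots F_k$ if
$$|X(t,x)|\le\int\prod_j|F_j(t,x+h_j)|\,d\mu(h)$$
for a positive measure $\mu$ of mass $O(1)$, independent of $(t,x)$. Sums on the right are read term by term. *Every norm estimate for a product below is uniform under independent translations of its factors.* By Minkowski's inequality, it then applies to anything that the product dominates.

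We use three standard facts.

**(T1)** If $F$ has spectrum in $|\xi|\lesssim K$, then $F_x\preceq KF$. If it has spectrum in $|\xi|\gtrsim K$, then $F\preceq K^{-1}F_x$. A bilinear multiplier with symbol $m(\xi/K,\xi'/K)$, $m\in C_c^\infty$, is a superposition of products of translates, of total mass $O(1)$.

**(T2)** For $m\in C_c^\infty$,
$$G\,m(D/K)F-F\,m(-D/K)G=\partial_x\Phi,\qquad \Phi\preceq K^{-1}FG.$$
To see this, integrate $GF^{-h}-G^hF=-\partial_x\int_0^hG^sF^{s-h}ds$ against the kernel.

**(T3)** If $v$ has spectrum in $[K/2,2K]$, then $Dv=\frac54Kv+\mu*v$ for a measure with $\|\mu\|\le\frac34K$. This is the interpolation formula behind the sharp Bernstein inequality [1, Ch. 11], applied to $e^{-5iKx/4}v$.

Put $\lambda=1$ for (gKdV) and $\lambda=0$ for (NLS), and let $\mathcal L=\partial_t+\lambda\partial_x^3$.

**Lemma 4.** *Suppose $\mathcal L\rho_j=\partial_xF_j+H_j$ on $J\times\mathbb R$ for $j=1,2$. Let $\chi_j\in C_c^\infty(\mathbb R)$ and*
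$$A_j=\|\chi_j\rho_j\|_{L^\infty_tL^1_x}+\|\chi_jH_j-\chi_j'F_j+\lambda\chi_j'''\rho_j\|_{L^1_{t,x}}.$$
*Then*
$$\Big|\iint\chi_1\chi_2(F_1\rho_2-F_2\rho_1)+3\lambda\iint(\chi_1'\chi_2\rho_{1,x}\rho_2-\chi_1\chi_2'\rho_1\rho_{2,x})\Big|\le2A_1A_2 .$$

*Proof.* We have
$$\mathcal L(\chi\rho)=\partial_x(\chi F+3\lambda\chi'\rho_x)+\chi H-\chi'F+\lambda\chi'''\rho.\tag{2.1}$$
Differentiate $\iint_{x<x'}(\chi_1\rho_1)(x)(\chi_2\rho_2)(x')\,dx\,dx'$ in time. The two contributions of $\lambda\partial_x^3$ cancel after integration by parts. Now integrate over $J$. ∎

## 3. The one-step estimate

**Normalization of (gKdV).** Assume for now that $f$ is smooth. Put $W(u)=C_*(1+u^2)+f(0)u-\int_0^uf$ with $C_*$ large. In a frame moving with speed $2C_*$, the equation is
$$u_t+u_{xxx}=\partial_xW'(u),\qquad W=\tfrac\beta4u^4+G,\quad |G'''|\lesssim1,\quad W\ge1+u^2+\tfrac\beta8u^4,$$
and $W'(0)=0$. Define
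$$a=W''(u),\qquad y=u_{xx}-W'(u),\qquad v_K=\partial_x^{-2}P_K^+y.$$
Since $u_t=-y_x$,
$$\mathcal Ly=ay_x.\tag{3.1}$$

**Normalization of (NLS).** Put $W=C_*+\frac12\int_0^{|u|^2}p$, with $C_*$ so large that $1\le W\sim\langle u\rangle^{2n+2}$. Here $v_K$ denotes either of $P_K^\pm u$. Statements and sums involving $v_K$ include both signs.

In both cases let $e=\frac12|u_x|^2+W$. Given $E\ge1$, define the energy excess
$$\Delta(t)=\sup_I\int_I(e(t,x)-E)\,dx,$$
where $I$ runs over all bounded intervals.

**Proposition 5.** *Let $\sigma>3/2$, with $\sigma<2$ for (gKdV), and let $E\ge1$. There are $T\in(0,1]$ and $N_*$ with the following property. Let $N\ge N_*$ and*
$$\gamma_K=N^{d/2-1}(N/K)^\sigma.$$
*Let $u\in C([0,T'];H^\infty)$, $T'\le T$, be a solution with $\Delta(0)\le EN^d$ and $\|v_K(0)\|_{L^2[K^d]}\le\gamma_K/4$ for $K\ge N$. Then, on $[0,T']$,*
$$\Delta(t)\le5EN^d,\tag{B1}$$
$$\|v_K(t)\|_{L^2[K^d]}\le\gamma_K\qquad(K\ge N).\tag{B2}$$
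*For (gKdV), $T$ and $N_*$ depend on $f$ only through $\beta$ and bounds for $\|G'''\|_\infty$, $W(0)$ and $|W''(0)|$.*

### The bootstrap

We choose constants in this order: a small dyadic $\kappa\le2^{-10}$, a large $\ell$, a large $L$, a small $T$, and a large $N_*$. Constants in $\lesssim$ and $\preceq$ may depend on the equation, $\sigma$, $E$ and $\kappa$, but not on $\ell,L,T,N$. Set
$$R_K=\max(K,N)^d,\qquad \delta_K=\max(1,N/K),\qquad T_K=T\delta_K^{-\ell},$$
$$e_K=b_K^2=\tfrac12|P_{\le\kappa K}u_x|^2+W,\qquad Z_K=\sum_{K'>K}K'|v_{K'}|.$$
Note that $b_K\ge1$, and $b_K\preceq b_{K'}\preceq e^{1/2}$ for $K\le K'$.

Assume (B1) and (B2) on $[0,\tau]$. Assume also that, for all $K\ge N^{2/3}$ and all $J\subset[0,\tau]$ with $|J|\le T_K$,
$$\sup_h\|b_Kv_K^h\|_{2;N^d}\le L(N/K)^{d/2}\gamma_K,\tag{B3}$$
and, for (gKdV) only,
$$\sup_h\|\partial_x(v_K\overline{v^h_{K'}})\|_{2;R_K}\le L\gamma_K^2\qquad(K\le K'\le\kappa^{-4}K).\tag{B4}$$

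We will improve $5$ to $4$ in (B1), and gain a factor $1/2$ in (B2)–(B4). The proposition then follows by continuity in $\tau$. Indeed, $e-W(0)\in C_tL^1_x$, and since $u\in C_tH^\infty$, only finitely many $K$ are at issue for a given solution.

The hypotheses give
$$\|e\|_{\infty,1;R}\lesssim R\quad(R\ge N^d),\qquad \|v_K\|_{\infty,2;R_K}\lesssim\gamma_K\quad(K\ge N^{2/3}).\tag{3.2}$$
For $K<N$ the second bound follows from $v_K\preceq K^{-1}e^{1/2}$. This is clear for (NLS), and is (5.2) below for (gKdV).

If $K\le N^{3/4}$, then $T_K\le N^{-\ell/4}$. By (3.2) and Bernstein's inequality, the left sides of (B3) and (B4) are $O(N^{C-\ell/8})$, with $C$ independent of $\ell$. So the improved bounds hold in this range when $\ell$ and $N$ are large.

**From now on fix $M\ge N^{3/4}$ and $J\subset[0,\tau]$ with $|J|\le T_M$.** We write
$$X\lessapprox Y\ \text{ if }\ X\le C(\ell,L)\,\delta_M^{C_0}\,Y,\qquad\qquad X\lll Y\ \text{ if }\ X\lessapprox|J|^{c_0}Y.$$
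The exponents $C_0,c_0>0$ may change from line to line, but depend only on $\sigma$ and $n$. We take $\ell\ge C_0/c_0$ for the finitely many pairs that occur. Then $X\lll Y$ implies $X\le C(\ell,L)T^{c_0}Y$, and the choice of $T$ makes this factor as small as we wish.

We use (B3) and (B4) only at frequencies $K\ge\kappa^4M$, which exceed $N^{2/3}$ for large $N$. For such $K$, the interval $J$ is a union of $O_\ell(1)$ intervals of length at most $T_K$. Hence (B4) holds on $J$ up to a constant $C_\ell$, and
$$\|b_Kv_K\|_{2;R}\le C_\ell L\,(R/K^d)^{1/2}\gamma_K\qquad(R\ge N^d).\tag{3.3}$$

Write $Z=Z_{\kappa^4M}$. We have
$$\|Z\|_{\infty,2;R_M}\lesssim M\gamma_M\lessapprox N^{d/2},\qquad \sum_{K>N}K^2\|v_K\|_{2;N^d}\lll N^{1+d/2}.\tag{3.4}$$
The last bound follows from $\|v_K\|_{2;N^d}\le\min(|J|^{1/2},L(N/K)^{d/2})\gamma_K$ and $\sigma>3/2$.

For each equation we will prove three density–flux identities:
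$$\mathcal L|v_M|^2=\partial_xF_1+H_1,\qquad \|H_1\|_{1;R_M}+R_M^{-1}\|F_1\|_{1;R_M}\lll\gamma_M^2,\tag{I}$$
$$\mathcal Le_M=\partial_xF_2+H_2,\qquad \|H_2\|_{1;N^d}+N^{-d}\|F_2\|_{1;N^d}\lll N^d,\tag{II}$$
$$\mathcal Le=\partial_xF_3,\qquad N^{-d}\|F_3\|_{1;N^d}\lll N^d.\tag{III}$$

**Lemma 6.** *These identities imply the improvements of (B1) and (B2). Moreover, let $\mathfrak b=\sup_h\|b_Mv_M^h\|_{2;N^d}$. For every $h$ and every cutoff $\chi$ for an interval of length $N^d$,*
$$\Big|\iint\chi\,\big(F_1^he_M-F_2|v_M^h|^2\big)\Big|\lesssim N^d\gamma_M^2+\lambda N^{-2}M\,\mathfrak b^2.\tag{3.5}$$

*Proof.* For $M\ge N$ we may take $J=[0,\tau]$. Integrating (I) against a cutoff gives $\|v_M(t)\|^2_{L^2[M^d]}\le\frac3{16}\gamma_M^2+\frac1{16}\gamma_M^2$.

Given any interval $I$, integrate (III), with $M=N$, against a smooth function that equals $1$ on $I$ and falls to $0$ over distance $N^d$. This gives $\Delta(t)\le\Delta(0)+2EN^d+N^d\le4EN^d$.

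For (3.5), apply Lemma 4 with $\rho_1=|v_M^h|^2$, $\rho_2=e_M$ and $\chi_2=\chi$. Let $\chi_1$ be a cutoff for an interval of length $3R_M$ containing $\operatorname{supp}\chi$. Then $A_1\lesssim\gamma_M^2$, $A_2\lesssim N^d$ and $\chi_1'\chi_2=0$. When $\lambda=1$, the remaining term is a multiple of $\iint(\chi'\rho_1)_xe_M=O(N^{-2}M\mathfrak b^2)$. ∎

It remains to prove (I)–(III) and to improve (B3) and (B4). Below, $P=P_{\le\kappa M}$ and $Q=1-P^2$. Thus $QP_K=0$ for $K<\kappa M$.

## 4. Proposition 5 for (NLS)

Write $\mathcal N=p(|u|^2)u$. Since $\langle u\rangle^{n+2}$ and its derivative are $O(e)$, (3.2) gives $\langle u\rangle^{n+2}\lesssim N$. By Hölder's inequality, (3.2) and (3.3),
$$\|\langle u\rangle^nv_K\|_{2;R_K}\lesssim\|b_Kv_K\|_{2;R_K}^{\frac n{n+1}}\|v_K\|_{2;R_K}^{\frac1{n+1}}\lll\gamma_K.\tag{4.1}$$
If $\kappa$ is small in terms of $n$, then $\tilde P_K$ annihilates $\mathcal N(P_{\le\kappa K}u)$. Hence $\tilde P_K\mathcal N\preceq\langle u\rangle^{2n}P_{>\kappa K}u$, and (4.1) gives
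$$\|v_K\,\tilde P_K\mathcal N\|_{1;R_K}\lll\gamma_K^2\qquad(K\ge\kappa M).\tag{4.2}$$

Identity (I) now holds with $F_1=-2\operatorname{Re}(\bar v_MDv_M)$ and $H_1=2\operatorname{Im}(\bar v_MP_M^\pm\mathcal N)$.

Identity (III) holds with $F_3=-\operatorname{Im}(\bar u_xu_{xx}+\bar{\mathcal N}u_x)$. Its estimate follows from
$$\|u_x\|_{2;N}+\|Z\|_{2;N}\lessapprox N^{1/2},\qquad \|u_{xx}\|_{2;N}+\|\mathcal N\|_{2;N}\lll N^{3/2},\tag{4.3}$$
which are consequences of (3.2), (3.4) and $|\mathcal N|\lesssim NW^{1/2}$.

For (II), compute
$$\partial_te_M=-\partial_x\operatorname{Im}(\overline{Pu_x}Pu_{xx})+\operatorname{Im}(\overline{Pu_x}\,P\mathcal N_x)+\operatorname{Im}(\mathcal N\bar u_{xx}).$$
By (T2), the last two terms equal $\operatorname{Im}(\mathcal N\,\overline{Qu_{xx}})$ up to a flux dominated by $\mathcal Nu_x$. Expand $Q=\sum_KQP_K\tilde P_K$ and move $\tilde P_K$ onto $\mathcal N$, again by (T2). We obtain
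$$F_2=-\operatorname{Im}(\overline{Pu_x}Pu_{xx})+F,\qquad F\preceq\mathcal N(b_M+Z),\qquad H_2\preceq\sum_{K\ge\kappa M}K^2v_K\tilde P_K\mathcal N.$$
So (II) follows from (4.2), (4.3) and $\sum_{K\ge\kappa M}K^2\gamma_K^2\lessapprox N$.

To improve (B3) we use (3.5). The nonlinear flux contributes at most a constant times
$$\Big(\|\langle u\rangle^{n+1}\|_\infty\|\langle u\rangle^nv_M\|_{2;N}+\|v_M\|_\infty\|\langle u\rangle^nZ\|_{2;N}\Big)\,\mathfrak b\ \lll\ (N+M^{3/2}\gamma_M)\gamma_M^2\ \lessapprox\ N\gamma_M^2.$$
The quadratic part of $F_2$ contributes at most $C\kappa M\mathfrak b^2$, with $C$ absolute. By (T3), or its reflection, and Cauchy–Schwarz,
$$\sup_h\Big|\iint\chi e_MF_1^h\Big|\ge2\big(\tfrac54-\tfrac34\big)M\,\sup_h\iint\chi e_M|v_M^h|^2.$$
Taking the supremum over $\chi$ gives $(1-C\kappa)M\mathfrak b^2\lesssim N\gamma_M^2$. For $\kappa$ small and $L$ large, this improves (B3). ∎

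## 5. Proposition 5 for (gKdV)

Here $\gamma_K=(N/K)^\sigma$, so $\gamma_K\lessapprox N/K\lessapprox1$ for $K\ge\kappa^4M$. Put $\Lambda=W(u)^{1/4}\ge1$ and $V_K=2\operatorname{Re}v_K=\partial_x^{-2}P_Ky$.

### 5.1. Basic bounds

We claim that
$$|W^{(j)}(u)|\lesssim\Lambda^{4-j}\ \ (j=1,2,3),\qquad \beta|u|\lesssim\Lambda,\qquad\Lambda\lesssim N^{2/3}.\tag{5.1}$$
The first two statements are immediate unless $j=1$ and $\beta=0$. In that case use $0\le W(u\pm\Lambda)\le\pm W'(u)\Lambda+C\Lambda^4$. It follows that $\Lambda^3$ and its $x$-derivative are $O(e)$. Then (3.2) gives the third statement.

For $K\ge N^{2/3}$ we therefore have $|W'(u)|\lesssim KW^{1/2}$. From $u_{xx}=y+W'(u)$ and $\partial_xW'(u)=au_x$ we get
$$P_{\le K}y,\ K^2v_K\ \preceq\ Kb_{K'}\ \preceq\ Ke^{1/2}\qquad(K'\ge2K/\kappa),\tag{5.2}$$
$$P_{>K}u_x\preceq Z_K+W^{1/2},\qquad P_{>K}u_x\preceq Z_K+K^{-2}\Lambda^2u_x.\tag{5.3}$$
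In particular $e^{1/2}\preceq b_K+Z_{\kappa K}$ for $K\ge\kappa^3M$.

For such $K$ we also have
$$\alpha_K:=P_{>K/64}\,a\ \preceq\ \delta_K^2K^{-1}(b_K+\Lambda Z_{\kappa K}).\tag{5.4}$$
Indeed, $a=3\beta u^2+G''(u)$, and $P_{>K/64}G''(u)\preceq K^{-1}u_x$. Since $P_{>K/64}$ annihilates $(P_{\le\kappa K}u)^2$, (5.3) gives
$$\beta P_{>K/64}(u^2)\preceq\Lambda P_{>\kappa K}u\preceq K^{-1}(\Lambda Z_{\kappa K}+K^{-2}\Lambda^3u_x).$$
Finally, $K^{-2}\Lambda^3\lesssim\delta_K^2$.

Next, for $K\ge\kappa^4M$,
$$\|\Lambda v_K\|_{2;R_K}+\|v_K\|_{4,\infty;R_K}\lll\gamma_K.\tag{5.5}$$
For the first term use $\|\Lambda v\|_2^2\le\|\Lambda^2v\|_2\|v\|_2$, with (3.2) and (3.3). For the second, apply
$$\|\rho\|_\infty^3\lesssim\|\rho_x\|_2^2\|\rho\|_1+\|\rho\|_1^3$$
to $\rho=|v_K|^2$ on an interval of length $R_K$. With (B4) this gives $\|v_K\|_{6,\infty;R_K}\lessapprox\gamma_K$. Then use Hölder's inequality in time.

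From (3.2), (3.4), (5.2)–(5.5) and Bernstein's inequality,
$$\|u_x\|_\infty\lesssim N^{3/2},\qquad\|u_{xx}\|_{2;N^2}\lll N^2,\qquad\|\alpha_K\|_{2;N^2}\lll N/K.\tag{5.6}$$

Direct computation gives
$$\mathcal LW=\partial_x\big(au_x^2+\tfrac12W'^2\big)+au_xu_{xx},\qquad \mathcal L\tfrac12(Pu_x)^2=\partial_x\tfrac32(Pu_{xx})^2+Pu_x\,\partial_xP(au_x).\tag{5.7}$$
With the identity in place of $P$, these add up to (III) with $F_3=\frac32u_{xx}^2+2au_x^2+\frac12W'^2$. The required estimate follows from (5.6) and $|F_3|\lesssim u_{xx}^2+\Lambda^2e$.

### 5.2. Interactions of comparable frequencies

Fix $K\ge\kappa M$ and let $\mathcal K=\{K':\kappa^2K\le K'\le\kappa^{-2}K\}$. Put $P_{\mathcal K}=\sum_{\mathcal K}P_{K'}$ and
$$V=\sum_{\mathcal K}V_{K'},\qquad U=u-V,\qquad z_K=\sum_{\mathcal K}|v_{K'}|,\qquad \tilde v=|v_{K/2}|+|v_K|+|v_{2K}|.$$
Then $U_x=w_1+w_2$, where
$$w_1=(1-P_{\mathcal K})u_x,\qquad w_2=\partial_x^{-1}P_{\mathcal K}W'(u).$$
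By (5.3), both $w_j$ are dominated by $b_{K/2}+Z_{\kappa^{-2}K}$. By (5.2), $\tilde v\preceq K^{-1}b_{K'}$ for $K'>\kappa^{-2}K$. So (3.3) gives
$$\|w_j\tilde v\|_{2;R}\lessapprox R^{1/2}K^{-1}\gamma_K\qquad(R\ge N^2,\ j=1,2).\tag{5.8}$$

**Lemma 7.** *Let $\zeta=m_1(D/K)V_K$ and $\eta=m_2(D/K)V$, where $m_1,m_2$ are real, even and smooth. Then*
$$a\,\zeta\,\eta_x=\partial_xF+H,\qquad F\preceq\Lambda^2z_K^2,\qquad\|H\|_{1;R_K}\lll\gamma_K^2.$$

*Proof.* All norms use intervals of length $R_K$. Write $\zeta=s_1(D)V$ and $\eta=s_2(D)V$, where $s_1$ is supported in $K/2\le|\xi|\le2K$.

*Step 1: null forms.* Call a bilinear multiplier $\mathsf n$ *null* if its symbol is a fixed smooth function of $(\xi/K,\xi'/K)$ that vanishes when $\xi^2=\xi'^2$. We claim that
$$\sup_h\|\mathsf n(V,V^h)\|_2\lessapprox K^{-1}\gamma_K^2.\tag{5.9}$$
The spectrum of $V$ stays away from $0$, so there the symbol is smoothly divisible by $(\xi^2-\xi'^2)/K^2$. By (T1), it suffices to treat $K^{-2}\partial_x(V_xV^h-VV_x^h)$.

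Expand this in terms of $v=v_{K'}$, $v_*=v^h_{K''}$ and their conjugates, with $K',K''\in\mathcal K$. The terms $\partial_x(v_x\bar v_*-v\bar v_{*x})$ are controlled by (T1) and (B4). For the terms $\partial_x(v_xv_*-vv_{*x})$, use (T1), (B4) and the identity
$$|v_xv_*-vv_{*x}|^2=|\partial_x(v\bar v_*)|^2-\partial_x|v|^2\,\partial_x|v_*|^2.$$
This proves (5.9).

*Step 2: the coefficient $W''(U)$.* Let $\Gamma=\sup_{|s|\le|V|}|W'''(U+s)|$. We have $V\preceq|u|+K^{-2}\Lambda^3\preceq|u|+\Lambda$. If $\beta>0$, then $V\preceq\Lambda$. If $\beta=0$, then $\Gamma\lesssim1$ and $V\preceq\Lambda^2$. In both cases
$$\Gamma\preceq\Lambda,\qquad\Gamma V\preceq\Lambda^2,\qquad W''(U)\preceq\Lambda^2.$$

As a quadratic form in $V$, the product $\zeta\eta_x$ has the symmetrized symbol
$$\tfrac i2\big(\xi's_1(\xi)s_2(\xi')+\xi s_1(\xi')s_2(\xi)\big).$$
This vanishes when $\xi+\xi'=0$. It is supported where $|\xi|$ or $|\xi'|$ lies in $[K/2,2K]$. Hence $\zeta\eta_x=q_x$ with $q\preceq\tilde vz_K$, and
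$$W''(U)\zeta\eta_x=\partial_x(W''(U)q)-W'''(U)U_xq.$$
The flux is dominated by $\Lambda^2z_K^2$. By (5.5) and (5.8), the last term has $L^1$ norm
$$\lesssim\|\Lambda z_K\|_2\|U_x\tilde v\|_2\lll\gamma_K^2.\tag{5.10}$$

*Step 3: the coefficient $A=a-W''(U)$.* Here $|A|\le\Gamma|V|$, and $\|\Gamma V\|_2\lll\gamma_K$ by (5.5). Put $\psi=(s_1s_2)(D)V$. Then $\zeta\eta_x-\psi V_x$ is $K$ times a null form. By (5.9), its product with $A$ has $L^1$ norm $\lll\gamma_K^3\lessapprox\gamma_K^2$. It remains to treat $A\psi V_x$.

We compare $\psi$ with a local multiple of $V$. Times at which $V\equiv0$ contribute nothing. At other times put
$$\omega(x)=K\langle Kx\rangle^{-8},\qquad\varrho=(\omega*V^2)^{1/2},\qquad\theta=\varrho^{-2}\,\omega*(\psi V).$$
Since $V$ is band-limited, $|V|+K^{-1}|V_x|\lesssim\varrho$. Also
$$|\theta|\varrho\le(\omega*\psi^2)^{1/2}\preceq v_K.$$
For the last step, write $\psi=k*V_K$ with $k$ a Schwartz kernel at scale $K^{-1}$, and use Minkowski's inequality with $(\omega*k^2)^{1/2}\lesssim K\langle Kx\rangle^{-4}$.

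Let $\nu(x',x'')=\psi(x')V(x'')-\psi(x'')V(x')$, and define $\mathcal B\ge0$ by
$$\mathcal B(x)^2=\int\omega(x-x'')\nu(x,x'')^2dx''+\iint\omega(x-x')\omega(x-x'')\nu(x',x'')^2dx'dx''.$$
Each function $\nu(x+h',x+h'')$ is a null form in translates of $V$. So $\|K\mathcal B\|_2\lessapprox\gamma_K^2$ by (5.9). We have the identities
$$\varrho(x)^2\big(\psi(x')-\theta(x)V(x')\big)=\int\omega(x-x'')V(x'')\nu(x',x'')\,dx'',$$
$$\varrho(x)^2\theta_x(x)=\int\omega'(x-x')V(x')\big(\psi(x')-\theta(x)V(x')\big)dx'.$$
Since $|\omega'|\lesssim K\omega$, Cauchy–Schwarz gives
$$\varrho\,|\psi-\theta V|\le\mathcal B,\qquad\varrho^2|\theta_x|\lesssim K\mathcal B.$$

Finally, let $\mathcal G(U,V)=\int_0^V(W''(U+s)-W''(U))\,s\,ds$. Then $\partial_V\mathcal G=AV$, $|\mathcal G|\le\Gamma|V|^3$ and $|\partial_U\mathcal G|\le\Gamma V^2$. By the chain rule,
$$A\psi V_x=\partial_x(\theta\mathcal G)+A(\psi-\theta V)V_x-\theta_x\mathcal G-\theta\,\partial_U\mathcal G\,U_x.$$
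The flux $\theta\mathcal G$ is dominated by $\Lambda^2z_K^2$. The next two terms are $O(\Gamma|V|\,K\mathcal B)$, so their $L^1$ norm is $\lll\gamma_K^3\lessapprox\gamma_K^2$. The last term is dominated by $\Lambda z_Kv_KU_x$, and (5.10) applies. ∎

### 5.3. The mass identity

**Lemma 8.** *Let $K\ge M$ and $\phi=m(D/K)v_K$, with $m$ real and smooth. Then*
$$\mathcal L|\phi|^2=\partial_x(3|\phi_x|^2+F)+H,\qquad F\preceq\Lambda^2z_K^2,\qquad\|H\|_{1;R_K}\lll\gamma_K^2.$$
*In particular, (I) holds.*

*Proof.* We have $\mathcal L|\phi|^2=3\partial_x|\phi_x|^2+2\operatorname{Re}(\bar\phi\,\mathcal L\phi)$. By (3.1), $\mathcal L\phi=K^{-2}\tilde m(D/K)(ay_x)$, with $\tilde m$ real and supported in $[1/2,2]$. Split
$$y=V_{xx}+Y+\sum_{K'>\kappa^{-2}K}\partial_x^2V_{K'},\qquad Y=P_{\le\kappa^2K/2}\,y.$$
All norms below use intervals of length $R_K$.

*Comparable frequencies.* Move $\tilde m$ onto $\phi$ by (T2), at the cost of a flux dominated by $\Lambda^2z_K^2$. What remains is $a\zeta\eta_x$, with $\zeta=2\operatorname{Re}(\tilde m(D/K)\phi)$ and $\eta=K^{-2}V_{xx}$. Lemma 7 applies.

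*Low frequencies.* By Fourier support, $a$ may be replaced by $\alpha_K$. By (5.2), $Y_x\preceq K^2b_K$. So (5.4) bounds the $L^1$ norm of this contribution by
$$\lessapprox\|b_Kv_K\|_2\big(K^{-3}\|Y_x\|_2+K^{-1}\|\Lambda Z_{\kappa K}\|_2\big).$$
Use (5.2) for the frequencies of $Y$ up to $N$, and (B2) for the others. Since $1<\sigma<2$,
$$\|Y_x\|_2\lesssim|J|^{1/2}\Big(\min(N,K)^2R_K^{1/2}+\sum_{N<K'<K}K'^3\frac K{K'}\gamma_{K'}\Big)\lesssim|J|^{1/2}K^3\gamma_K.$$
By (3.3) and (5.5), the contribution is $\lll\gamma_K^2$.

*High frequencies.* In the term indexed by $K'$, we may replace $a$ by $\alpha_{K'}$. By (5.4) and $v_K\preceq K^{-1}b_{K'}$, its $L^1$ norm is
$$\lessapprox\Big(\frac{K'}K\Big)^2\|b_{K'}v_{K'}\|_2\big(\|v_K\|_2+K^{-1}\|\Lambda Z_{\kappa K'}\|_2\big)\lll\frac{K'}K\gamma_{K'}\gamma_K.$$
Here (3.3) with $R=R_K$ supplied a factor $K/K'$. The sum over $K'$ is $\lll\gamma_K^2$.

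The flux bound in (I) follows from (3.2) and $M^2+\Lambda^2\lesssim R_M$. ∎

### 5.4. The low-frequency energy identity

**Lemma 9.** *Identity (II) holds with $F_2=\frac32(Pu_{xx})^2+F$ and $F\preceq\Lambda^2(e+Z^2)$.*

*Proof.* Add the two identities in (5.7) and move $\partial_xP$ by (T2). Up to fluxes dominated by $\Lambda^2e$, the source is
$$au_x\,Qu_{xx}=au_x\,Qy+\partial_xW'(u)\,QW'(u).$$
The multiplier $\partial_xP^2$ is odd. So (T2) shows that the last term is the derivative of a flux dominated by $W'^2\lesssim\Lambda^2e$.

Write $Qy=\sum_{K\ge\kappa M}K^2\zeta_K$. Each $\zeta_K=K^{-2}Q\partial_x^2V_K$ has the form required in Lemma 7, and only finitely many symbols $m_1$ occur. We claim that
$$a\zeta_Ku_x=\partial_xF^{(K)}+H^{(K)},\quad F^{(K)}\preceq K^{-1}\Lambda^2e^{1/2}z_K,\quad\|H^{(K)}\|_{1;N^2}\lll\gamma_K^2+\frac{N^2}{K^2}\gamma_K.\tag{5.11}$$
In the notation of §5.2,
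$$a\zeta_Ku_x=a\zeta_KV_x+(a-\alpha_K)\zeta_Kw_1+\alpha_K\zeta_Kw_1+a\zeta_Kw_2.$$

The first term is covered by Lemma 7, since $z_K\preceq K^{-1}e^{1/2}$. The second has spectrum in $|\xi|\ge K/4$, so by (T1) it is the derivative of an admissible flux. The third has norm $\lll(N/K)^2\gamma_K$, by (5.6) and (5.8).

For the fourth, (3.3) gives $\|a\zeta_K\|_{2;N^2}\lessapprox(N/K)\gamma_K$. It therefore suffices to show $\|w_2\|_{2;N^2}\lll N/K$. By Fourier support and (5.3),
$$w_2=\sum_{K'\in\mathcal K}\partial_x^{-2}P_{K'}\big(\alpha_{K'}u_x+(a-\alpha_{K'})P_{>\kappa K'}u_x\big)\preceq K^{-2}\sum_{K'\in\mathcal K}\big(\alpha_{K'}u_x+\Lambda^2Z_{\kappa K'}+K^{-2}\Lambda^4u_x\big).$$
Hence (5.1), (5.5) and (5.6) give
$$\|w_2\|_{2;N^2}\lll\frac{N^{3/2}}{K^2}\frac NK+\frac{N^{2/3}}K\gamma_K+\frac{N^{8/3}}{K^3}\frac NK\lessapprox\frac NK.$$
This proves (5.11).

Multiply (5.11) by $K^2$ and sum. The resulting flux is dominated by $\Lambda^2e^{1/2}Z$, and the source has norm $\lll N^2$. Finally, $\|F_2\|_{1;N^2}\lll N^4$ by (3.2), (3.4), (5.1) and (5.6). ∎

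### 5.5. Improving (B3)

We use (3.5). By (T1), the quadratic parts of the fluxes satisfy
$$\sup_{\chi,h}\,3\iint\chi e_M|\partial_xv_M^h|^2\ge cM^2\mathfrak b^2,\qquad\frac32\iint\chi(Pu_{xx})^2|v_M^h|^2\le C\kappa^2M^2\mathfrak b^2,$$
where $c$ and $C$ are absolute. We fix $\kappa$ so that $C\kappa^2\le c/2$.

The terms containing the nonlinear fluxes of Lemmas 8 and 9 are dominated by
$$\Lambda^2(e+Z^2)z_M^2\preceq\Lambda^2\big(b_{\kappa^2M}^2+Z^2\big)z_M^2.$$
By (3.3), (5.1) and $M\ge N^{3/4}$,
$$\|\Lambda^2b_{\kappa^2M}^2z_M^2\|_{1;N^2}\le C(\ell,L)\,N^{4/3}\frac{N^2}{M^2}\gamma_M^2\le C(\ell,L)\,N^{-1/6}\,N^2\gamma_M^2.$$
By (3.2), (3.3) and (5.5),
$$\|\Lambda^2Z^2z_M^2\|_{1;N^2}\le\|\Lambda^2z_M\|_{2;N^2}\|Z\|_{4,\infty;N^2}^2\|z_M\|_{\infty,2;N^2}\lll(M\gamma_M)^2\gamma_M^2\lessapprox N^2\gamma_M^2.$$
For $T$ small and $N$ large, (3.5) therefore gives $M^2\mathfrak b^2\lesssim N^2\gamma_M^2$, with a constant independent of $L$. For $L$ large, this improves (B3).

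### 5.6. Improving (B4)

Let $M\le M'\le\kappa^{-4}M$, $v=v_M$ and $v_*=v_{M'}^h$. Put $\pi(v)=\operatorname{Re}(\bar vDv)$. Since
$$\pi(v)=\tfrac M4\big(|v+M^{-1}Dv|^2-|v-M^{-1}Dv|^2\big),$$
Lemma 8 gives an identity for $\pi(v)$ with main flux $3\pi(v_x)$, and with $F$ and $H$ larger by a factor $M$. The same holds for $v_*$.

Apply Lemma 4 to the pairs $(\pi(v),|v_*|^2)$ and $(\pi(v_*),|v|^2)$, and add the results. Take $\chi_1=\chi_2=\chi$, a cutoff for an interval of length $R_M$. Then $A_1A_2\lesssim M\gamma_M^4$. There are two kinds of error terms.

- With $z=z_M+z_{M'}$, the nonlinear fluxes contribute $\lesssim M\|\Lambda^2z\|_2\|z\|_{4,\infty}^2\|z\|_{\infty,2}\lll M\gamma_M^4$.
- Any quartic term with a factor $\chi'$ and two derivatives is $\lesssim R_M^{-1}M^2\|v\|_\infty^2\|v_*\|_{2}^2\lesssim|J|M\gamma_M^4$.

The main term is $\iint\chi^2S$, where
$$S=3\big(\pi(v_x)|v_*|^2-\pi(v)|v_{*x}|^2+\pi(v_{*x})|v|^2-\pi(v_*)|v_x|^2\big).$$
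Assign the frequencies $\xi_1,-\xi_2,\xi_3,-\xi_4$ to $v,\bar v,v_*,\bar v_*$. The symbol of $S$ is
$$\tfrac32(\xi_1+\xi_2-\xi_3-\xi_4)(\xi_1\xi_2-\xi_3\xi_4).$$
On the hyperplane $\xi_1-\xi_2+\xi_3-\xi_4=0$, this equals
$$\tfrac32(\xi_1-\xi_4)(\xi_2-\xi_3)(\xi_1+\xi_2+\xi_3+\xi_4).$$
So, up to the derivative of a quartic term with two derivatives, $S$ equals
$$S_0=3\operatorname{Re}\Big(\partial_x\big(Dv\,\bar v_*+v\,\overline{Dv_*}\big)\,\overline{\partial_x(v\bar v_*)}\Big).$$
We conclude that $\iint\chi^2S_0\lesssim M\gamma_M^4$.

Let $\mathfrak c$ be the supremum of $\|\chi\,\partial_x(v\bar v_*)\|_{L^2_{t,x}}$ over $h$ and all translates of $\chi$. By (T3) and Cauchy–Schwarz,
$$\sup_{\chi,h}\iint\chi^2S_0\ge3\big(\tfrac54-\tfrac34\big)(M+M')\,\mathfrak c^2.$$
Hence $\mathfrak c\lesssim\gamma_M^2$, with a constant independent of $L$. This improves (B4) and completes the proof of Proposition 5. ∎

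## 6. Proofs of the main results

### A priori bound

Let $\sigma$ be as in Proposition 5, and let $u$ be an $H^\infty$ solution with $\|u_0\|_{X_d^\sigma}\le B$. Choose $E=E(B)\ge\|e(0)\|_\infty$, so that $\Delta(0)\le0$. For (gKdV),
$$\|P_Ku-V_K\|_{L^2[K^2]}=\|\partial_x^{-3}P_K(au_x)\|_{L^2[K^2]}\lesssim K^{-2}\|au_x\|_\infty\qquad(K\ge2).\tag{6.1}$$
So for both equations $\|v_K(0)\|_{L^2[K^d]}\lesssim_BK^{-\sigma}$. The hypotheses of Proposition 5 therefore hold for some $N_0=N_0(B)$.

The conclusions (B1) and (B2) for $N$ imply the hypotheses for $8N$, **with the same $E$**. Hence (B1) and (B2) hold on $[jT,(j+1)T]$ with $N=8^jN_0$, for as long as the solution exists.

By Bernstein's inequality, together with (5.3) and (6.1) for (gKdV), these bounds control $\|u\|_{W^{1,\infty}}$ and $\|u\|_{X_d^\sigma}$ by a fixed power of $N$. This proves (1.1) for $t\ge0$. Time reversal gives $t\le0$.

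By the classical energy method (see [7] for gKdV), $H^\infty$ data have local $H^\infty$ solutions, which continue while $\|u\|_{W^{1,\infty}}$ stays bounded. So these solutions are global.

### Higher regularity for (gKdV)

Let $f$ be smooth and $\sigma\ge2$, and put $\mu(t)=\|u(t)\|_{X_2^\sigma}$. On a compact time interval we already control $\|u\|_{W^{1,\infty}}$, and we let constants depend on it. We claim that
$$\|\partial_xP_KW'(u)-a\,\partial_xP_Ku\|_{L^2[K^2]}\lesssim K^{-\sigma}\mu.\tag{6.2}$$
This is clear for bounded $K$. For large $K$, use Meyer's decomposition [16]:
$$W'(u)=\sum_{K'}a_{K'}P_{K'}u,\qquad a_{K'}=\int_0^1W''(P_{<K'}u+sP_{K'}u)\,ds.$$
Here $\|\partial_x^ja_{K'}\|_\infty\lesssim K'^{\,j-1}$ for $j\ge1$, and $\|a_{K'}-a\|_\infty\lesssim1/K'$.

If $K'\le K/16$, only $P_{>K/16}a_{K'}$ matters. The contribution is then $O((K'/K)^{j-2}K'^{-\sigma}\mu)$, which sums acceptably for $j>\sigma+2$.

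If $K'>K/16$, replace both $a_{K'}$ and $a$ by $\bar a=P_{\le K/64}a$. The coefficients change by $O(1/K)$, which is acceptable. What remains is $[\partial_xP_K,\bar a]\sum_{K'\sim K}P_{K'}u$. This is dominated by $\sum_{K'\sim K}P_{K'}u$, because $\bar a$ is Lipschitz. This proves (6.2).

For a cutoff $\chi$ of an interval of length $K^2$, (6.2) and integration by parts give $\big|\frac d{dt}\int\chi(P_Ku)^2\big|\lesssim K^{-2\sigma}\mu^2$. Gronwall's inequality now bounds $\mu$.

### Existence

Given $u_0\in X_d^\sigma$, let $u_0^{(k)}=\phi(x/k)P_{\le k}u_0$ for dyadic $k$, where $\phi$ is real, $\hat\phi\in C_c^\infty$ and $\phi(0)=1$. These Schwartz functions are bounded in $X_d^\sigma$ and converge locally uniformly to $u_0$. If $g$ is not smooth, mollify it as well; the constants in Proposition 5 stay uniform.

On compact time intervals, the corresponding solutions are bounded in $X_d^\sigma\subset C^{\sigma-1/2}$. By the equation and interpolation, they are equicontinuous in time with values in $C_b^1$. So a subsequence converges locally uniformly, together with its $x$-derivative. The limit satisfies (a), and (1.1) in the stated range of $\sigma$.

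### Uniqueness

Let $w$ be the difference of two solutions in $L^\infty_tW^{1,\infty}$ with the same data. Let $w_\varepsilon$ be a spatial mollification, and put $\chi_R=\operatorname{sech}(x/R)$ for $R\ge1$.

For (gKdV), $w_t+w_{xxx}=(cw)_x$ with $c\in L_t^\infty W^{1,\infty}$. The commutator $r_\varepsilon=((cw)_\varepsilon-cw_\varepsilon)_x$ is uniformly bounded and tends to $0$ almost everywhere. Also
$$\Big|\frac d{dt}\int\chi_Rw_\varepsilon^2\Big|\le C\int\chi_Rw_\varepsilon^2+\frac3R\int\chi_R(\partial_xw_\varepsilon)^2+\int\chi_Rr_\varepsilon^2.$$
The middle term is bounded uniformly in $R$ and $\varepsilon$. Apply Gronwall's inequality, let $\varepsilon\to0$, and then let $R\to\infty$. This shows $w\in L^\infty_tL^2_x$.

Now take the limits in the opposite order. The middle term tends to $0$ as $R\to\infty$, and $r_\varepsilon\to0$ in $L^2_{t,x}$ by Friedrichs' lemma. Hence $w=0$.

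For (NLS), mollification justifies
$$\Big|\frac d{dt}\int\chi_R|w|^2\Big|\le C\int\chi_R|w|^2+R^{-2}\int\chi_R|w_x|^2.$$
The last term is $O(1/R)$, so again $w=0$.

### Properties (c) and (d)

Suppose data bounded in $X_d^\sigma$ converge locally uniformly. By compactness and uniqueness, their solutions converge locally uniformly.

If uniform continuity in $L^\infty$ failed, there would be bounded sequences of data with $\|u_0^k-\tilde u_0^k\|_\infty\to0$ and $|u^k-\tilde u^k|(t_k,x_k)\ge\varepsilon$, where $|t_k|\le t_0$. Translate $x_k$ to $0$ and pass to a subsequence. Both sequences of data then have the same local limit, which is a contradiction.

Interpolation with the $X_d^\sigma$ bound gives (c). Applying (c) to $u_0$ and its translates shows that sufficiently accurate almost periods of $u_0$ are $\varepsilon$-almost periods of $u(t)$. This is (d). Theorems 1 and 2 are proved. ∎

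### Proof of Corollary 3

Write KdV as $q_t+q_{xxx}=6qq_x$, and let $q_0\in X_2^\sigma$. By Galilean invariance we may add a constant to $q_0$, so assume $1\le q_0\le B^2$.

The interval $[1,B]$ is forward invariant for the equation $r'=q_0-r^2$. Solutions started at $x=-k$ therefore have a subsequential limit $r_0:\mathbb R\to[1,B]$ with $r_0'+r_0^2=q_0$. Since $q_0$ is Hölder continuous, $r_0\in C^{1+\varepsilon}\subset X_2^\varepsilon$ for some $\varepsilon>0$.

For large $K$ we have $P_K(r^2)\preceq rP_{>K/16}r$. So squaring preserves $X_2^s\cap L^\infty$ for every $s>0$. Iterating the equation for $r_0$ gives $r_0\in X_2^{\sigma+1}$.

Theorem 1, with $f(r)=-2r^3$, gives a global solution $r\in L^\infty_{\rm loc}X_2^{\sigma+1}$. Its Miura transform $q=r_x+r^2$ solves KdV, because this holds for the smooth approximations, which converge locally uniformly with their $x$-derivatives. Thus $q$ satisfies (a), and (1.1) when $\sigma<1$.

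By [2], two bounded, weak-$*$ continuous distributional solutions of KdV that agree at one time agree at all times. Properties (c) and (d) follow as above. ∎
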